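\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\bbH}{\mathbb H}
\newcommand{\bbT}{\mathbb T}
\newcommand{\w}{\mathrm w}
\newcommand{\LE}{\mathrm{LE}}
\newcommand{\wind}{\mathrm{wind}}

\title{The critical point of the loop $O(n)$ model\\ for $-2\le n<0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Nienhuis predicted in 1982 that, for $-2\le n\le 2$, the loop $O(n)$ model on the hexagonal lattice has its critical point at $x_c(n)=1/\sqrt{2+\sqrt{2-n}}$. We prove this for every $n\in[-2,0)$. The zeros of the partition function avoid the disc $|x|\le x_c(n)$ and accumulate at $x_c(n)$, the free energy is singular at this point, and the two-point function decays exponentially below it but is not summable at it. To our knowledge, this is the first interval of values of $n$ on which Nienhuis' curve is shown to be the location of the transition. In probabilistic terms, the walk which pays a factor $\lambda\in(0,1]$ for each loop that it erases has connective constant $\sqrt{2+\sqrt{2+2\lambda}}$.

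The proof uses Smirnov's parafermionic observable twice. Started from the boundary, it gives the positivity of all partition functions, by continuation along the critical curve. Started from the bulk, with a modified weight for the loops around the starting point, it rules out exponential decay. The second step also covers $0<n\le1$, but we do not locate the transition for any new positive value of $n$.
\end{abstract}

\section{Introduction}

\subsection{Historical background}

Domany, Mukamel, Nienhuis and Schwimmer \cite{DMNS} introduced the loop $O(n)$ model as a graphical counterpart of the spin $O(n)$ model, in which the number $n$ of spin components becomes a free parameter.

Let $\bbT$ be the triangular lattice generated by $1$ and $e^{i\pi/3}$. Let $\bbH$ be the dual hexagonal lattice, whose vertices are the centres of the faces of $\bbT$. A \emph{loop} is a cycle of $\bbH$, and a \emph{path} is always self-avoiding. For a finite set $\Omega$ of vertices of $\bbH$, the partition function is the polynomial
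\[
Z_\Omega=Z_\Omega(n,x):=\sum_{\omega}x^{|\omega|}n^{\ell(\omega)}.
\]
The sum runs over the collections $\omega$ of vertex-disjoint loops with all vertices in $\Omega$. Here $|\omega|$ is their total length and $\ell(\omega)$ is their number. The \emph{relative weight} of a path $\gamma$ in $\Omega$ and the \emph{two-point function} are
\[
\w_\Omega(\gamma):=x^{|\gamma|}\,\frac{Z_{\Omega\setminus\gamma}}{Z_\Omega},
\qquad
G_\Omega(u,v):=\sum_{\gamma:u\to v}\w_\Omega(\gamma),
\]
where $|\gamma|$ is the number of edges of $\gamma$, and $\Omega\setminus\gamma$ is obtained by deleting its vertices.

Nienhuis \cite{Nie82,Nie84} predicted that for every $n\in[-2,2]$ the critical point of the model is
\[
x_c(n):=\frac1{\sqrt{2+\sqrt{2-n}}}.
\]
For $n>0$, the terms of $Z_\Omega$ define a probability measure on loop configurations. For $n<0$ they do not. The critical point is then the first singularity of the free energy, or the point at which the two-point function stops decaying exponentially; we will see that the two notions agree. In this range the probabilistic object is a self-interacting walk, described in Section~\ref{sec:walk}.

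The following results are the closest to ours.
\begin{itemize}[noitemsep]
\item For $n=1$, the prediction is the classical critical point of the Ising model, and the transition is sharp \cite{ABF}.
\item For $n=0$, it is the theorem of Duminil-Copin and Smirnov \cite{DS} on the connective constant of the hexagonal lattice. The identity behind their proof holds for all $n\in[-2,2]$; see \cite{Smi,BBGDG,EGGL}.
\item For $n\in[1,2]$, Duminil-Copin, Glazman, Peled and Spinka \cite{DGPS} proved that loops are macroscopic at $x=x_c(n)$. Their theorem does not say that $x_c(n)$ is the first such point.
\item Large loops were later found in regions above the curve \cite{CGHP,GL}. In particular, Glazman, Harel and Zelesko \cite{GHZ} treated all $n\in[1,2]$ and $x\in[1/\sqrt2,1]$.
\item Exponential decay is known for $n>0$ and $x<x_c(0)+\varepsilon(n)$ \cite{Tag}, and for $n>1$ and $x<x_c(1)+\varepsilon(n)$ \cite{GM}.
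\end{itemize}
These works identify $x_c(n)$ as the transition point only for $n=0$ and $n=1$. In this paper we do so on the whole negative half of Nienhuis' range.

\subsection{Main results for the loop $O(n)$ model}

Fix a vertex $o$ of $\bbH$. Let $\Lambda_k$ be the set of vertices within Euclidean distance $k$ of $o$, and let $\partial\Lambda_k$ consist of those which have a neighbour outside $\Lambda_k$. We write $d$ for the graph distance in $\bbH$.

\begin{theorem}\label{thm:main}
Let $n\in[-2,0)$ and $x_c=x_c(n)$.
\begin{enumerate}[label={\rm(\roman*)}]
\item No $Z_\Omega$ has a zero in the complex disc $|x|\le x_c$. The smallest positive zero of $Z_{\Lambda_k}$ decreases to $x_c$ as $k\to\infty$.
\item The free energy $f(x):=\lim_k|\Lambda_k|^{-1}\log Z_{\Lambda_k}$ exists and is analytic in the disc $|x|<x_c$. It has no analytic continuation to a neighbourhood of $x_c$.
\item For $0<x\le x_c$, the two-point function $G_{\Lambda_k}$ increases to a limit $G$. For every $y<x_c$ there is $C<\infty$ such that
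\[
G(u,v)\le C\,(x/y)^{d(u,v)}\qquad\text{for all $x\le y$ and all $u,v$.}
\]
At $x=x_c$, one has $\sum_vG(o,v)=\infty$.
\end{enumerate}
\end{theorem}

The last assertion follows from a bound which is uniform in the scale. This bound holds on the whole part of Nienhuis' curve that is not covered by \cite{DGPS}.

\begin{theorem}\label{thm:lower}
For $n\in[-2,1]$, $x=x_c(n)$ and every integer $k\ge1$,
\[
\sum_{v\in\partial\Lambda_k}G_{\Lambda_k}(o,v)\ge\frac14 .
\]
\end{theorem}

Negative loop weights are the worst case for the zeros of the partition function. We therefore also obtain an optimal zero-free region.

\begin{corollary}\label{cor:zero}
Let $N\in(0,2]$. Then $Z_\Omega(n,x)\neq0$ for all finite $\Omega$ and all complex $n$ and $x$ with $|n|\le N$ and $|x|\le1/\sqrt{2+\sqrt{2+N}}$. The bound on $|x|$ cannot be increased.
\end{corollary}

We stress what is not proved. For $0<n\le2$, Nienhuis' conjecture asserts exponential decay for all $x<x_c(n)$ and macroscopic loops for all $x\ge x_c(n)$. We do not settle this part of the conjecture, which is the part of greatest probabilistic interest. Our proof relies on a monotonicity in $x$ which we only have for $n\le0$.

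\subsection{The walk representation}\label{sec:walk}

Let $\pi$ be a nearest-neighbour walk on $\bbH$ with $|\pi|$ steps. Erasing its cycles in the order in which they are formed gives a path $\LE(\pi)$. We call $\pi$ \emph{admissible} if it never steps to the penultimate vertex of its current loop-erasure, so that every erased cycle is a loop. Let $e(\pi)$ be the number of erased loops. Throughout the paper,
\[
\lambda:=-n/2 .
\]
Weighting $\pi$ by $\lambda^{e(\pi)}$ gives a version of the loop-weighted walk of Helmuth \cite{Hel}. At $\lambda=0$ it is the self-avoiding walk.

The next identity is an instance of Viennot's theory of heaps \cite{Vie}; see also \cite{Hel}. We include the short proof. It uses the recursion
\begin{equation}\label{eq:rec}
Z_\Omega=Z_{\Omega\setminus v}+n\sum_{C\ni v}x^{|C|}Z_{\Omega\setminus C},\qquad v\in\Omega,
\end{equation}
where the sum runs over the loops in $\Omega$ through $v$. We set
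\begin{equation}\label{eq:RU}
R_{\Omega,v}:=\frac{Z_{\Omega\setminus v}}{Z_\Omega}=\frac1{1-U_{\Omega,v}},
\qquad
U_{\Omega,v}:=2\lambda\sum_{C\ni v}x^{|C|}\frac{Z_{\Omega\setminus C}}{Z_{\Omega\setminus v}} .
\end{equation}

\begin{proposition}\label{prop:walk}
For any complex $n$, any finite $\Omega$ and any path $\gamma$ in $\Omega$, one has, as formal power series in $x$,
\[
\w_\Omega(\gamma)=\sum_{\substack{\pi\text{ admissible in }\Omega\\ \LE(\pi)=\gamma}}\lambda^{e(\pi)}x^{|\pi|}.
\]
In particular, $R_{\Omega,v}$ is the generating function of the admissible walks in $\Omega$ from $v$ to $v$.
\end{proposition}

\begin{proof}
We use induction on $|\Omega|$. Let $L_{\Omega,v}$ be the generating function of the admissible walks in $\Omega$ from $v$ to $v$. Write $\gamma=(v_0,\dots,v_k)$ and $\Omega_i=\Omega\setminus\{v_0,\dots,v_{i-1}\}$. Cutting $\pi$ at its last visits to $v_0,\dots,v_{k-1}$ shows that the right-hand side equals $x^k\prod_iL_{\Omega_i,v_i}$. The left-hand side equals $x^k\prod_iR_{\Omega_i,v_i}$. It therefore suffices to prove that $L_{\Omega,v}=R_{\Omega,v}$.

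An admissible walk from $v$ to $v$ is a sequence of excursions. An excursion steps to a neighbour $u$ of $v$, follows an admissible walk in $\Omega\setminus v$ to a neighbour $u'\ne u$ of $v$, and steps back to $v$. Its last step erases a loop $C\ni v$, and each such loop occurs with two orientations. By the induction hypothesis in $\Omega\setminus v$, the generating function of the excursions is $U_{\Omega,v}$. We conclude by \eqref{eq:RU}.
\end{proof}

Consider now walks in the whole lattice. Define
\[
c_k(\lambda):=\sum_{\substack{\pi\text{ admissible}\\ \pi_0=o,\ |\pi|=k}}\lambda^{e(\pi)},
\qquad
\chi(x):=\sum_{k\ge0}c_k(\lambda)x^k .
\]
Let $R(x)=\sum_kr_kx^k$ be the same series restricted to the walks which end at $o$. By transitivity of $\bbH$, neither series depends on $o$. The following theorem extends the main result of \cite{DS}, which is the case $\lambda=0$.

\begin{theorem}\label{thm:connective}
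For every $\lambda\in(0,1]$,
\[
\lim_{k\to\infty}c_k(\lambda)^{1/k}=\sqrt{2+\sqrt{2+2\lambda}} .
\]
\end{theorem}

The link between zeros of the partition function and long walks is provided by the next result, which does not use integrability.

\begin{theorem}\label{thm:equiv}
For $n<0$ and $y>0$, the following conditions are equivalent:
\begin{itemize}[noitemsep]
\item[{\bf P1}] $Z_\Omega(n,x)>0$ for all finite $\Omega$ and all $x\in(0,y)$;
\item[{\bf P2}] $R(x)<\infty$ for all $x\in(0,y)$;
\item[{\bf P3}] $\chi(x)<\infty$ for all $x\in(0,y)$.
\end{itemize}
\end{theorem}

Two difficulties separate our setting from that of \cite{DS}. The first is that the terms in the parafermionic identity have no sign a priori, since partition functions could vanish before $x$ reaches $x_c(n)$. We exclude this by moving along the critical curve from $n=0$.

The second is that the identity started from the boundary does not detect criticality when $n<0$. It remains valid for all $n<-2$, although $x_c(n)$ is subcritical when $n$ is very negative; see the remark at the end of the paper. We therefore start the observable in the bulk. The loops around the starting point must then have weight $2-n^2$, and the argument works because $2-n^2\ge n$ for $n\in[-2,1]$.

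\paragraph{Organization.} Section~\ref{sec:mono} collects the monotonicity properties of the walk representation. Theorem~\ref{thm:equiv} is proved in Section~\ref{sec:equiv}. Section~\ref{sec:para} derives the parafermionic identity and uses it to prove the remaining results.

\section{Monotonicity and comparison between domains}\label{sec:mono}

In this section $n<0$, so that $\lambda>0$. For power series $A$ and $B$, we write $A\preceq B$ if every coefficient of $A$ is at most the corresponding coefficient of $B$. A series with non-negative coefficients is also regarded as a function of $x\ge0$ with values in $[0,\infty]$.

For an arbitrary set of vertices $\Omega$, finite or not, let $R_{\Omega,v}$ be the generating function of the admissible walks in $\Omega$ from $v$ to $v$. Then
\begin{equation}\label{eq:Rmono}
1\preceq R_{\Omega,v}\preceq R_{\Omega',v}\preceq R\qquad\text{whenever }v\in\Omega\subset\Omega' .
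\end{equation}
For a finite set $S=\{v_1,\dots,v_k\}\subset\Omega$, put
\begin{equation}\label{eq:Q}
Q_\Omega(S):=\prod_{i=1}^kR_{\Omega\setminus\{v_1,\dots,v_{i-1}\},v_i}.
\end{equation}
For finite $\Omega$, this is $Z_{\Omega\setminus S}/Z_\Omega$. For infinite $\Omega$, it is the coefficientwise limit of such ratios. In both cases it does not depend on the ordering of $S$.

We omit the subscript when $\Omega$ is the whole lattice. For a path or a loop $\gamma$, we set $\w(\gamma):=x^{|\gamma|}Q(\gamma)$. Proposition~\ref{prop:walk} gives
\begin{equation}\label{eq:chi}
\chi=\sum_{\gamma\text{ starting at }o}\w(\gamma).
\end{equation}
Finally, $S^K$ denotes the set of vertices within graph distance $K$ of $S$.

\begin{lemma}\label{lem:Q}
The following properties hold.
\begin{enumerate}[label={\rm(\alph*)},noitemsep]
\item $Q_\Omega(S)\preceq Q_{\Omega'}(S')$ if $S\subset S'$ and $\Omega\subset\Omega'$.
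\item $Q(S\cup S')\preceq Q(S)Q(S')$. In particular, the weight of a path obtained by concatenating $\gamma$ and $\gamma'$ is at most $\w(\gamma)\w(\gamma')$.
\item If $D_1,\dots,D_m$ are disjoint and $S_i\subset D_i$, then $\prod_iQ_{D_i}(S_i)\preceq Q(\bigcup_iS_i)$.
\item Suppose that $R(x)<\infty$, and set $\varepsilon_K:=\sum_{j>K}r_jx^j$. Then, at this value of $x$,
\[
Q(S)\le(1+\varepsilon_K)^{|S|}\,Q_{S^K}(S).
\]
\item $|n|\sum_{C\ni o}\w(C)=R-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Items (a)--(c) follow by applying \eqref{eq:Rmono} to each factor of \eqref{eq:Q}. In (a) and (b), list the vertices of $S$ first. In (c), note that $D_i$ contains no vertex of $S_j$ for $j\ne i$.

For (d), let $v\in S\cap\Omega$. A walk from $v$ which leaves $S^K$ has more than $K$ steps. Hence
\[
R_{\Omega,v}\le R_{\Omega\cap S^K,v}+\varepsilon_K\le(1+\varepsilon_K)R_{\Omega\cap S^K,v},
\]
and we apply this to each factor of \eqref{eq:Q}. For (e), divide \eqref{eq:rec} by $Z_\Omega$ and let $\Omega$ increase to the whole lattice.
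\end{proof}

The next lemma is the classical induction of Shearer \cite{She}, in the form developed by Scott and Sokal \cite{SS}.

\begin{lemma}\label{lem:shearer}
Let $y>0$ be such that $Z_\Omega(n,y)>0$ for all finite $\Omega$. Then, for all finite $\Omega$ and $v\in\Omega$, the series $R_{\Omega,v}$ converges at $y$, and $Z_\Omega$ has no zero in the disc $|x|\le y$. Moreover, $R(x)\le(1-(x/y)^6)^{-1}$ for $0\le x<y$.
\end{lemma}

\begin{proof}
Assume that the first two claims hold for all proper subsets of $\Omega$. By \eqref{eq:RU} and \eqref{eq:Q}, the series $U_{\Omega,v}$ is a finite sum of terms $2\lambda x^{|C|}Q_{\Omega\setminus v}(C\setminus v)$. It thus has non-negative coefficients and converges absolutely for $|x|\le y$. In this disc it equals $1-Z_\Omega/Z_{\Omega\setminus v}$, so that $U_{\Omega,v}(y)<1$.

Consequently $|U_{\Omega,v}|<1$ throughout the disc, which proves both claims for $\Omega$. Loops have length at least $6$, so $U_{\Omega,v}(x)\le(x/y)^6$ for $0\le x<y$. The last claim follows by letting $\Omega$ increase to the whole lattice.
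\end{proof}

\section{Proof of Theorem~\ref{thm:equiv}}\label{sec:equiv}

Lemma~\ref{lem:shearer} shows that {\bf P1} implies {\bf P2}. Conversely, $1/Z_\Omega=Q_\Omega(\Omega)\preceq R^{|\Omega|}$. If $R(x)<\infty$, the series $Q_\Omega(\Omega)$ thus converges at $x$ to a positive number, whose inverse is $Z_\Omega(n,x)$. Hence {\bf P2} implies {\bf P1}. Since $R\preceq\chi$, condition {\bf P3} implies {\bf P2}.

It remains to deduce {\bf P3} from {\bf P2}. For the self-avoiding walk, this is Hammersley's theorem that polygons and walks have the same growth rate \cite{Ham}. Here paths interact through the erased loops. We therefore glue only paths that lie in disjoint domains, as is done in \cite{DGPS} for $n\ge1$.

Let $h$ denote the vertical coordinate. Every vertex has a strictly higher and a strictly lower neighbour, and every edge changes $h$ by $1/(2\sqrt3)$ or $1/\sqrt3$. Call a path of positive length \emph{ascending} if its first vertex is among its lowest and its last vertex is among its highest. Its \emph{span} is the difference between these two heights. A path is \emph{descending} if its reversal is ascending.

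\begin{lemma}\label{lem:asc}
Assume {\bf P2} and let $0<x<y$. There exist $C<\infty$ and $\theta<1$ such that, for all $u$ and $v$,
\[
\sum_{\gamma:u\to v\text{ ascending}}\w(\gamma)\le C\,\theta^{\,d(u,v)}.
\]
\end{lemma}

\begin{proof}
Fix $x_1\in(x,y)$. Choose $K$ so large that $\theta:=(1+\varepsilon_K)x/x_1<1$, where $\varepsilon_K$ is evaluated at $x$. Define
\[
p(\gamma):=x_1^{|\gamma|}\,Q_{\gamma^K}(\gamma)\big|_{x_1}.
\]
By Lemma~\ref{lem:Q}(d), the weight at $x$ satisfies $\w(\gamma)\le(1+\varepsilon_K)\theta^{|\gamma|}p(\gamma)$. It is therefore enough to bound $P:=\sum_{\gamma\in\mathcal A}p(\gamma)$ uniformly over $u$, $v$ and finite families $\mathcal A$ of ascending paths from $u$ to $v$.

Let $\eta$ be a path from $v$ made of $m$ strictly upward steps. Since $\bbH$ is bipartite, we can choose $m\in\{4K+1,4K+2\}$ so that $\eta$ ends at $u+\tau$ for some translation $\tau$ of the lattice. Given $\gamma_1,\dots,\gamma_M\in\mathcal A$, concatenate
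\[
\gamma_1,\ \eta,\ \gamma_2+\tau,\ \eta+\tau,\ \dots,\ \gamma_M+(M-1)\tau,\ \eta+(M-1)\tau .
\]
The result is an ascending path from $u$ to $u+M\tau$, which we call a \emph{chain}. The path $\eta$ gains more than $2K/\sqrt3$ in height. Hence the $K$-neighbourhoods of the $M$ pieces $\gamma_i+(i-1)\tau$ are disjoint.

All chains stay within a bounded distance of the line $u+\mathbb R\tau$, which is not horizontal. There is thus a horizontal translation $\tau'$, independent of $M$, such that the $K$-neighbourhood of any chain is disjoint from the $K$-neighbourhood of the $\tau'$-translate of any chain. Take one chain and one translated chain. Join their starting points by a fixed path running below them. Join their endpoints by a translate of a fixed path running above them.

This produces a loop $C$ through $u$. For a given $M$, the loop determines its $2M$ pieces. Lemma~\ref{lem:Q}(a) and (c) show that its weight at $x_1$ is at least $c\,x_1^{2Mm}$ times the product of the values of $p$ on the pieces, where $c>0$ does not depend on $M$. Summing over the pieces and using Lemma~\ref{lem:Q}(e), we get
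\[
c\,(x_1^mP)^{2M}\le\frac{R(x_1)-1}{|n|}<\infty\qquad\text{for every }M .
\]
Hence $P\le x_1^{-m}$, which is the required uniform bound.
\end{proof}

We finish with the decomposition of Hammersley and Welsh \cite{HW}. Fix $x<y$. Let $\beta_T$ be the maximum, over starting vertices, of the total weight of the ascending and descending paths of span $T$. The spans are multiples of $1/(2\sqrt3)$, and there are two translation classes of vertices. Lemma~\ref{lem:asc} thus gives $\sum_T\beta_T<\infty$.

Consider a path of positive length whose first vertex is among its lowest. Cut it at its last highest vertex. Cut the remainder at its last lowest vertex, and continue alternately. The pieces are ascending or descending, and their spans satisfy $T_1\ge T_2>T_3>\cdots$. By Lemma~\ref{lem:Q}(b), the paths which start at a given vertex and never go below it have total weight at most
\[
H:=R(x)+\Big(\sum_T\beta_T\Big)\prod_T(1+\beta_T)<\infty,
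\]
where the term $R(x)$ accounts for the path of length zero.

An arbitrary path from $o$ splits at one of its lowest vertices into two such paths, one of which ends at $o$ after reversal. By \eqref{eq:chi}, Lemma~\ref{lem:Q}(b) and translation invariance, $\chi(x)\le2H^2<\infty$. This proves {\bf P3}. \qed

\section{Proofs of Theorems~\ref{thm:main}, \ref{thm:lower} and \ref{thm:connective}}\label{sec:para}

\subsection{The input from the parafermionic observable}

Let $n\in[-2,2]$ and set $s:=\frac3{4\pi}\arccos(-n/2)$. At $x=x_c(n)$,
\begin{equation}\label{eq:trig}
2x\cos\tfrac{\pi s}3=1,\qquad 2\cos\tfrac{4\pi s}3=-n,\qquad 2\cos\tfrac{8\pi s}3=n^2-2 .
\end{equation}
Note that $s\in[0,\frac38]$ for $n\le0$, and that $s\in[0,\frac12]$ for $n\le1$.

Let $\Omega$ be the set of vertices lying in a bounded convex subset of the plane. Fix $v_1\in\Omega$ and an edge $e$ incident to $v_1$, with midpoint $a$. The other endpoint of $e$ may or may not belong to $\Omega$.

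An \emph{open path} starts at $a$ towards $v_1$, and passes through $k\ge0$ distinct vertices $v_1,\dots,v_k$ of $\Omega$, turning left or right at each. It stops at the midpoint of the edge by which it leaves $v_k$. Its length is $|\gamma|=k$, and $\wind(\gamma)$ is the sum of its turning angles $\pm\pi/3$. The other endpoint of its last edge is denoted by $t(\gamma)$; for the empty path, $t(\gamma):=v_1$. We say that $\gamma$ \emph{exits} if $t(\gamma)\notin\Omega$.

Let $\widetilde Z_S$ be the partition function in $S$ in which the loops surrounding $a$ have weight $2-n^2$ instead of $n$. Loops which contain $e$ do not count as surrounding $a$. Put
\[
Y:=\sum_{C\subset\Omega,\ C\ni e}x^{|C|}\widetilde Z_{\Omega\setminus C}.
\]

When $a$ is on the boundary, the following lemma is Smirnov's relation \cite[Lemma~4]{Smi} summed over the vertices, as in \cite{DS,BBGDG,DGPS}. Changing the weight of the loops around a marked point is a familiar device in the Coulomb gas method \cite{Nie84}. For $n=0$ the new weight is $2$, and nested honeycomb polygons with this weight are studied in \cite{OAI}.

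\begin{lemma}\label{lem:flux}
For $n\in[-2,2]$ and $x=x_c(n)$,
\[
\sum_{\gamma\text{ exits}}\cos\big(s\,\wind(\gamma)\big)\,x^{|\gamma|}Z_{\Omega\setminus\gamma}
=\widetilde Z_\Omega-\big(n+\cos2\pi s\big)Y .
\]
\end{lemma}

\begin{proof}
Consider the pairs $(\gamma,\omega)$ in which $\gamma$ is an open path and $\omega$ is a collection of disjoint loops in $\Omega\setminus\gamma$ that does not use $e$. Give such a pair the weight $e^{is\,\wind(\gamma)}x^{|\gamma|}$ times the weight of $\omega$ in $\widetilde Z$. The pairs are of four types:
\begin{itemize}[noitemsep]
\item \emph{exiting}, if $t(\gamma)\notin\Omega$;
\item \emph{returning}, if $\gamma$ is non-empty and its last edge is $e$;
\item \emph{free}, if $t(\gamma)\in\Omega$ lies neither on $\gamma$ nor on $\omega$;
\item \emph{blocked}, in all other cases.
\end{itemize}

The pairs with empty $\gamma$ have total weight $\widetilde Z_\Omega-nY$. Every other pair arises from a unique free pair by extending the path through $t(\gamma)$, to the left or to the right. By the first identity in \eqref{eq:trig}, the two extensions together have the same weight as the free pair. Thus the total weight of all pairs is $\widetilde Z_\Omega-nY$ plus that of the free pairs. In other words,
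\begin{equation}\label{eq:types}
\text{exiting}+\text{returning}+\text{blocked}=\widetilde Z_\Omega-nY .
\end{equation}

The blocked pairs come in triples. A triple is indexed by an open path $\gamma_0$, a loop $C$ through $t(\gamma_0)$ which avoids $e$ and the vertices of $\gamma_0$, and a collection $\omega'$ of loops in $\Omega\setminus(\gamma_0\cup C)$. One member is $(\gamma_0,\omega'\cup\{C\})$. In the other two, the loops are those of $\omega'$, and the path continues $\gamma_0$ around $C$ in one of the two directions, stopping half an edge before $t(\gamma_0)$.

The path $\gamma_0$ does not cross $C$, so it arrives from the side of $C$ which contains $a$. Traversed counterclockwise, $C$ turns by $2\pi$ in total.
\begin{itemize}
\item If $a$ is outside $C$, then the turn of $C$ at $t(\gamma_0)$ is $+\pi/3$, whereas the path entering $C$ turns there by $-\pi/3$. The counterclockwise continuation thus adds $4\pi/3$ to the winding, and the clockwise one adds $-4\pi/3$. The weight of the triple is a multiple of $n+2\cos\frac{4\pi s}3=0$.
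\item If $a$ is inside $C$, the signs of these two turns are reversed, and the continuations add $\pm8\pi/3$. The weight of the triple is a multiple of $2-n^2+2\cos\frac{8\pi s}3=0$.
\end{itemize}
Hence the blocked pairs contribute zero.

Returning paths are in bijection with the loops through $e$, and they have winding $\pm2\pi$. The real part of their contribution is $\cos(2\pi s)Y$.

Finally, let $\gamma$ exit. A loop in $\Omega\setminus\gamma$ which surrounds $a$ would also surround $t(\gamma)\notin\Omega$, and convexity excludes this. Thus $\widetilde Z_{\Omega\setminus\gamma}=Z_{\Omega\setminus\gamma}$. The lemma is the real part of \eqref{eq:types}.
\end{proof}

Lemma~\ref{lem:flux} involves no division, so it holds whatever the signs of the partition functions.

\subsection{Positivity along the critical curve}

\begin{proposition}\label{prop:pos}
For all $n\in[-2,0]$ and all finite $\Omega$, one has $Z_\Omega(n,x_c(n))>0$.
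\end{proposition}

\begin{proof}
Let $T_k$ be the set of vertices of $\bbH$ in the triangle with corners $0$, $k$ and $ke^{i\pi/3}$, and let $T_0=\emptyset$. Every finite set has a translate in some $T_k$. We prove by induction on $k$ that
\[
g_k(n):=\min_{S\subset T_k}Z_S(n,x_c(n))>0\qquad\text{for all }n\in[-2,0].
\]
This is clear for $k=0$. Suppose that it holds for $k-1$ but not for $k$. The function $g_k$ is continuous and $g_k(0)=1$, so $g_k(n)=0$ for some $n\in[-2,0)$. Fix this $n$ and take $x=x_c(n)$.

Then $Z_S\ge0$ for all $S\subset T_k$, with equality for some $S$. Since $n<0$, the recursion \eqref{eq:rec} shows that adding a vertex of $T_k$ to a subset of $T_k$ cannot increase the partition function. Therefore $Z_{T_k}=0$.

Apply Lemma~\ref{lem:flux} to $\Omega=T_k$, with $e$ the leftmost edge that crosses the bottom side of the triangle. No loop in $T_k$ contains $e$ or surrounds $a$. We obtain
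\[
0=Z_{T_k}=\sum_{\gamma\text{ exits}}\cos\big(s\,\wind(\gamma)\big)\,x^{|\gamma|}Z_{T_k\setminus\gamma}.
\]
An exiting path is a simple curve in the triangle which meets the sides at right angles. Its winding is $\pi/3$, $-\pi/3$ or $-\pi$, according to whether it leaves through the left, right or bottom side. As $s\le3/8$, all the cosines are strictly positive. All the terms are therefore non-negative, and so they all vanish.

Now take $\gamma$ to be the path which runs through the $2k-1$ vertices of the bottom row and leaves through the right side. The set $T_k\setminus\gamma$ is a translate of $T_{k-1}$. By the induction hypothesis, this term is strictly positive, which is a contradiction.
\end{proof}

\subsection{Starting from the bulk}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $n\in[-2,1]$ and $x=x_c(n)$. Take $\Omega=\Lambda_k$, $v_1=o$ and any edge $e$ at $o$. All the partition functions $Z_S$ are positive. This is obvious for $n\ge0$, and is Proposition~\ref{prop:pos} for $n<0$.

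Write $2-n^2=n+\delta$, where $\delta=(2+n)(1-n)\ge0$. Expanding the weight of each loop that surrounds $a$ gives
\[
\widetilde Z_S=\sum_{\omega}\delta^{\ell(\omega)}x^{|\omega|}Z_{S\setminus\omega}\ \ge\ Z_S>0,
\]
where $\omega$ ranges over the collections of disjoint loops in $S$ which all surround $a$. In particular, $Y\ge0$.

Since $0\le4\pi s/3\le2\pi s\le\pi$, we have $\cos2\pi s\le\cos\frac{4\pi s}3=-n/2$. The right-hand side in Lemma~\ref{lem:flux} is therefore at least $\widetilde Z_\Omega-\frac n2Y$. For $n\le0$, this is at least $\widetilde Z_\Omega$. For $n>0$, it is at least $\widetilde Z_\Omega/2$, because $nY$ is the contribution to $\widetilde Z_\Omega$ of the configurations using $e$, and all weights are non-negative. Bounding the cosines by $1$, we find in both cases that
\[
\sum_{\gamma\text{ exits}}x^{|\gamma|}\frac{Z_{\Omega\setminus\gamma}}{Z_\Omega}\ge\frac12 .
\]

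Deleting the two half-edges of an exiting open path leaves a path from $o$ to $\partial\Lambda_k$ whose length is smaller by one. Each such path is obtained at most twice. The left-hand side is thus at most $2x\sum_{v\in\partial\Lambda_k}G_{\Lambda_k}(o,v)$. Since $x<1$, the theorem follows.
\end{proof}

\subsection{Completing the proofs}

Fix $n\in[-2,0)$ and write $x_c=x_c(n)$. By Proposition~\ref{prop:pos} and Lemma~\ref{lem:shearer}, no $Z_\Omega$ vanishes in the disc $|x|\le x_c$, and all the finite-volume series converge there. In particular, {\bf P1} holds with $y=x_c$, and hence so do {\bf P2} and {\bf P3}.

By Proposition~\ref{prop:walk}, for $0<x\le x_c$ the function $G_{\Lambda_k}(u,v)$ increases to the generating function $G(u,v)$ of all admissible walks from $u$ to $v$. Moreover, $\chi=\sum_vG(o,v)$. The sets $\partial\Lambda_k$ are pairwise disjoint, because the edges of $\bbH$ have length less than $1$. Theorem~\ref{thm:lower} therefore gives $\chi(x_c)=\infty$. Together with Theorem~\ref{thm:equiv}, this shows that
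\begin{equation}\label{eq:threshold}
\text{each of {\bf P1}, {\bf P2} and {\bf P3} holds if and only if }y\le x_c .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) The absence of zeros was shown above. Let $\rho(\Omega)\in(x_c,\infty]$ be the radius of convergence of $1/Z_\Omega=Q_\Omega(\Omega)$, that is, the smallest modulus of a zero of $Z_\Omega$. This series has non-negative coefficients. By Pringsheim's theorem, $\rho(\Omega)$ is itself a zero of $Z_\Omega$ whenever it is finite.

By Lemma~\ref{lem:Q}(a), $\rho(\Omega)$ is non-increasing in $\Omega$. If $\rho(\Lambda_k)\ge y>x_c$ for all $k$, then {\bf P1} holds for this $y$, contrary to \eqref{eq:threshold}. Hence $\rho(\Lambda_k)$ decreases to $x_c$.

(ii) We use the branch of $\log Z_\Omega$ which vanishes at $x=0$. The total length of a collection of disjoint loops is the number of vertices that it covers, so
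\[
x\,\partial_x\log Z_\Omega=\sum_{v\in\Omega}\big(1-R_{\Omega,v}\big).
\]
We have $R_{\Omega,v}\preceq R$, and the two series agree up to order $j$ if $v$ is at distance more than $j$ from the complement of $\Omega$. The average of $R_{\Lambda_k,v}$ over $v\in\Lambda_k$ thus converges to $R$, uniformly on compact subsets of the disc $|x|<x_c$. Consequently $f$ exists, is analytic in this disc, and satisfies $xf'(x)=1-R(x)$. By \eqref{eq:threshold}, the radius of convergence of $R$ is exactly $x_c$. By Pringsheim's theorem, $x_c$ is a singular point of $R$, and hence of $f$.

(iii) The convergence of $G_{\Lambda_k}$ and the divergence at $x_c$ were shown above. A walk from $u$ to $v$ has at least $d(u,v)$ steps. For $x\le y<x_c$, this gives $G(u,v)\le\chi(y)\,(x/y)^{d(u,v)}$, and $\chi(y)$ is finite.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zero}]
By Proposition~\ref{prop:walk}, $1/Z_\Omega$ is a power series in $\lambda$ and $x$ with non-negative coefficients. It converges at $\lambda=N/2$ and $x=x_c(-N)$. It therefore converges absolutely for $|n|\le N$ and $|x|\le x_c(-N)$, and its product with $Z_\Omega$ equals $1$ there. Optimality follows from Theorem~\ref{thm:main}(i) with $n=-N$.
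\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:connective}]
Take $n=-2\lambda$, so that $1/x_c=\sqrt{2+\sqrt{2+2\lambda}}$. By \eqref{eq:threshold}, both $\chi$ and $R$ have radius of convergence $x_c$. In particular, $\limsup_kc_k(\lambda)^{1/k}=1/x_c$.

After a return to $o$, the loop-erasure is trivial. This gives $r_{j+k}\ge r_jr_k$, and also $c_{2k}(\lambda)\ge r_{2k}$ and $c_{2k+1}(\lambda)\ge r_{2k}$. The coefficients $r_k$ vanish for odd $k$. They are positive for all large even $k$, since there are loops of lengths $6$ and $10$ through $o$. By Fekete's lemma, $r_{2k}^{1/(2k)}$ converges, and its limit must be $1/x_c$. Hence $\liminf_kc_k(\lambda)^{1/k}\ge1/x_c$.
\end{proof}

\begin{remark}
Some lower bound on $n$ is necessary. Every erased loop uses at least six steps, so $c_k(\lambda)\le(3\lambda^{1/6})^k$ for $\lambda\ge1$. On the other hand, $x_c(n)\le|n|^{-1/4}$. When $n$ is very negative, $x_c(n)$ therefore lies strictly inside the disc of convergence of $\chi$. Lemma~\ref{lem:flux} remains true for $n<-2$, with $s$ imaginary, and so does Proposition~\ref{prop:pos}. What fails is the proof of Theorem~\ref{thm:lower}, in which $\delta$ becomes negative and the cosines become unbounded.
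\end{remark}

\end{document}
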